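\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title{Algebraic cycles on a sixfold of generalised Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Beauville--Voisin conjecture is proved for every projective hyper-K\"ahler
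sixfold of generalised Kummer type: a polynomial in divisors and Chern classes
which vanishes in cohomology vanishes in the rational Chow ring. The part of the
Chow motive fixed by a natural group of order $32$ is shown to have a
multiplicative grading, for which these cycles are homogeneous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective complex variety, and write $CH(X)$ for its Chow ring
with rational coefficients. When $X$ is an abelian variety, O'Sullivan \cite{OS}
constructed a multiplicative section of the projection from $CH(X)$ onto the ring
of cycles modulo numerical equivalence. He ended by considering which other
varieties have such canonical cycles. The principal candidates are the
hyper-K\"ahler varieties. Following the case of K3 surfaces \cite{BV}, Beauville
\cite{Bea} predicted that their Chow rings split multiplicatively. Voisin
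\cite{Voi} formulated the consequence now called the Beauville--Voisin conjecture:
the subalgebra of $CH(X)$ generated by divisors and Chern classes injects into
cohomology.

This conjecture has been proved for various explicit families. Among them are
Hilbert schemes of few points on a K3 surface and Fano varieties of lines
\cite{Voi}, generalised Kummer varieties of abelian surfaces \cite{Fu}, and double
EPW quartics \cite{Maz}. These arguments use a particular geometric model, and to
our knowledge the conjecture has not been established for a whole deformation type
of dimension greater than $2$. We establish it here for the type
$\mathrm{Kum}^3$, that of the generalised Kummer sixfolds. The result covers
polarisations of every degree and all Picard numbers. The closest earlier result is
that of Floccari and Fu \cite{FF}, who treated the subalgebra generated by divisors
alone.

Let $X$ be a projective variety of type $\mathrm{Kum}^3$. The automorphisms of $X$
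acting trivially on $H^2$ and $H^4$ form a group $G\cong(\Z/2)^5$. The fixed loci of
its non-trivial elements have sixteen components $W_\sigma$ of dimension $4$.
Floccari \cite{Flo} showed that $X/G$ has a crepant resolution $Y$ of type
$\mathrm{K3}^{[3]}$, and attached to $X$ a K3 surface $S_X$ with the same
transcendental Hodge lattice as $Y$. We write $h(X)$ for the Chow motive of $X$,
which is an algebra under the intersection product.

\begin{defn*}
Denote by $B(X)$ the subalgebra of $CH(X)$ generated by the divisors, the Chern
classes of $X$, and the classes of the $W_\sigma$. Denote by $B(X^m)$ the subalgebra
of $CH(X^m)$ generated by the pullbacks, along the projections, of $B(X)$ and of the
cycle $\sum_{g\in G}[\Gamma_g]$ on $X^2$, where $\Gamma_g$ is the graph of $g$.
\end{defn*}

\begin{thm*}
Let $X$ be a projective hyper-K\"ahler variety of type $\mathrm{Kum}^3$.
\begin{enumerate}
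\item\label{i:BV}
The cycle class map is injective on $B(X)$. In particular the Beauville--Voisin
conjecture holds for $X$.
\item\label{i:split}
There is a decomposition $h(X)^G=\bigoplus_{i=0}^6h^{2i}$, with $h^{2i}$ of
cohomology $H^{2i}(X,\Q)^G$, such that the product sends $h^{2i}\otimes h^{2j}$ into
$h^{2i+2j}$. Every element of $B(X)$ of codimension $i$ lies in the Chow group of
$h^{2i}$.
\item\label{i:powers}
If $h(S_X)$ is finite-dimensional in the sense of Kimura and O'Sullivan, then the
cycle class map is injective on $B(X^m)$ for every $m$.
\end{enumerate}
\end{thm*}

Thus every cohomology class generated by divisors and Chern classes has a canonical
lift to $CH(X)$, and the lifts are compatible with products. Statement
\ref{i:split} is Beauville's splitting for $X/G$, in the form of a multiplicative
Chow--K\"unneth decomposition \cite{SV}. The hypothesis of \ref{i:powers} is verified
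in \cite{FF} for infinitely many four-dimensional families.

The Theorem falls short of the full expected analogue of O'Sullivan's theorem. It
concerns only one dimension, and \ref{i:split} says nothing about the part of $h(X)$
on which $G$ acts non-trivially.

The proof passes through $Y$, and has three steps.

The first is a formula for the Chern character of $X$. On a common blow-up it differs
from that of $Y$ by a power series in the sixteen exceptional divisors. So
\ref{i:BV} follows from the Beauville--Voisin conjecture for $Y$.

The second step proves the conjecture for $Y$. We cannot assume that $Y$ is
birational to a Hilbert scheme. Its Picard number is however at least $17$, and this
makes it birational to a moduli space $M$ of sheaves on curves of genus $3$ in a K3
surface $S$. After deforming $S$ so that all these curves are integral, we express
integrals over $M$ as integrals over $S^{[6]}$. Markman's formula for the diagonal
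then reduces the vanishing of a cycle on $M$ to that of tautological cycles on
$S^5$, where a theorem of Voisin applies. The use of the diagonal to pass from a
moduli space to powers of $S$ comes from \cite{MZ}, \cite{Bul} and \cite{FLV}.

The third step descends the grading from $h(Y)$ to $h(X)^G$. The latter is the part
of $h(Y)$ fixed by sixteen involutions. We show that an involution of the algebra
$h(Y)$ which preserves the trace and fixes the transcendental motive is determined by
its action on cohomology. No finite-dimensionality is needed for this.

Section~\ref{s:moduli} treats the cycles on $M$, and Section~\ref{s:inv} its motive
and involutions. The Theorem is proved in Section~\ref{s:Kummer}.

Chow groups, cohomology and motives have rational coefficients. Motives are
contravariant and $\bL=\mathbf 1(-1)$, so that morphisms from $h(Z)(-m)$ to
$h(Z')(-n)$ are cycles of codimension $\dim Z+m-n$ on $Z\times Z'$. The Picard number
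of $Z$ is written $\rho(Z)$.

\section{Moduli spaces}\label{s:moduli}

\emph{In this section $S$ is a projective K3 surface with $\rho(S)\ge3$, and $H$ is a
primitive nef divisor class on $S$ with $H^2=4$.}

\subsection{Powers of a K3 surface}

Let $o=c_2(S)/24$ in $CH^2(S)$. Denote by $R(S^k)$ the subalgebra of $CH(S^k)$
generated by the pullbacks of divisors, of $o$, and of the diagonal. By the relations
of \cite{BV}, these algebras are stable under push forward along projections, and
under pullback along projections and diagonals.

Write $T$ for the orthogonal complement of $\NS(S)$ in $H^2(S)$. It has dimension at
least $2$. It is the cohomology of the direct summand $t$ of $h(S)$ cut out by
\[
[\Delta]-o\times S-S\times o-\sum_i D_i\times D_i^\vee,
\]
where the $D_i$ and $D_i^\vee$ are dual bases of $\NS(S)_\Q$. The group $O(T)$ acts on
$H^*(S)$, trivially on the algebraic classes. By the first fundamental theorem for
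the orthogonal group, the image of $R(S^k)$ in cohomology is $H^*(S^k)^{O(T)}$.

\begin{thm}[{\cite[Proposition 2.2]{Voi}, \cite{Yin}}]\label{t:VY}
The cycle class map is injective on $R(S^k)$ for $k\le2\dim T+1$. If $h(S)$ is
finite-dimensional, it is injective for every $k$.
\end{thm}

\subsection{Sheaves on curves}

Put $v=(0,H,4)$. Only finitely many classes $D\ne0,H$ are such that $D$ and $H-D$ are
both effective. None is proportional to $H$, because $H$ is primitive. Since
$\rho(S)\ge3$, we may fix a $v$-generic ample class $H'$, not proportional to $H$,
such that $\Q H+\Q H'$ contains none of these $D$.

Let $M$ be the moduli space of $H'$-stable sheaves on $S$ with Mukai vector $v$. It
is a projective hyper-K\"ahler variety of type $\mathrm{K3}^{[3]}$, and $H^2(M,\Z)$ is
identified with $v^\perp$ by the Mukai homomorphism (\cite{Yos}, \cite[\S\S2--3]{BM}).

A universal sheaf need not exist on $M\times S$. However the stable sheaves $F$
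equipped with a trivialisation of $\det R\Gamma(F)$ form a $\mu_4$-gerbe over $M$,
with the same rational Chow ring as $M$, and this gerbe carries a universal sheaf
$\sE$. We write
\[
e=\sum_je_j=\ch(\sE)\in CH(M\times S).
\]
Let $\sF$ be a family of such sheaves on $P\times S$, with classifying morphism
$\pi:P\to M$ and projection $\mathrm{pr}$ to $P$. Then
\begin{equation}\label{e:normal}
\pi^*e=\ch(\sF)\exp(-\zeta),\qquad \zeta=\tfrac14c_1(R\,\mathrm{pr}_*\sF).
\end{equation}

\begin{prop}\label{p:integrals}
For any $j_1,\dots,j_k$, the push forward to $S^k$ of the cycle
$\prod_i\mathrm{pr}_{M,i}^*\,e_{j_i}$ on $M\times S^k$ lies in $R(S^k)$.
\end{prop}

\begin{proof}
Choose a deformation of $(S,H,H')$ over a smooth curve such that the rational
N\'eron--Severi group of the geometric generic fibre is spanned by $H$ and $H'$. After
the curve is shrunk, the relative moduli space is smooth and projective, and $e$
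extends over it. Specialisation commutes with products and push forward, and it
preserves the algebras $R(S^k)$. So it is enough to treat the geometric generic
fibre, which we again call $S$.

Now $|H|=\bP^3$. Every curve $C$ in $|H|$ is integral, since a decomposition of $C$
would specialise to one excluded by the choice of $H'$. Thus $M$ parametrises the
torsion-free sheaves $F$ of rank $1$ on the curves $C$ with $\chi(F)=4$. We have
$\chi(\omega_C)=2$, so there is no non-zero map $F\to\omega_C$. Hence $H^1(F)=0$ and
$\dim H^0(F)=4$.

Let $P$ be the variety of pairs consisting of such an $F$ and a line in $H^0(F)$.
Then $\pi:P\to M$ is smooth with fibres $\bP^3$. The dual of a non-zero section
$\sO_C\to F$ is the inclusion of an ideal of colength $6$ in $\sO_C$. This identifies
$P$ with the relative Hilbert scheme of six points on the curves of $|H|$
\cite[Appendix B]{PT}. Therefore $P$ is the zero scheme in $S^{[6]}\times|H|$ of a
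section of $H^{[6]}\boxtimes\sO(1)$. It has the expected dimension $9$, so its class is
$c_6(H^{[6]}\boxtimes\sO(1))$.

Write $\mathcal Z$ for the universal subscheme, and $\mathcal L=H\boxtimes\sO(1)$ for
the line bundle of the universal curve. Duality shows that the universal sheaf $\sF$ on
$P\times S$ has class
\[
[\sF]=1-[\mathcal L^{-1}]+[\sO_{\mathcal Z}]^\vee[\mathcal L^{-1}]
\]
in $K$-theory. On the fibre of $\pi$ above $F$ it is $\sO(1)\boxtimes F$. Hence the class
$\zeta$ of \eqref{e:normal} has degree $1$ on the fibres, and $\pi_*(\zeta^3)=1$.

The push forward to be computed is thus that of
\[
c_6(H^{[6]}\boxtimes\sO(1))\cdot\zeta^3\cdot\prod_i\bigl(\ch(\sF)\exp(-\zeta)\bigr)_{j_i}
\]
from $S^{[6]}\times|H|\times S^k$ to $S^k$. Express the first factor and $\zeta$ by
Grothendieck--Riemann--Roch, using further copies of $S$, and integrate over $|H|$. We
are left with the push forward from some $S^{[6]}\times S^{k+l}$ of a polynomial in
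pullbacks of $H$, $o$ and the $\ch_j(\sO_{\mathcal Z})$. Its push forward to $S^{k+l}$
lies in $R(S^{k+l})$ by the recursion of Ellingsrud, G\"ottsche and Lehn (\cite{EGL};
see \cite[Proposition 2.6]{Voi} for the statement in the Chow ring). Projecting to $S^k$
gives the result.
\end{proof}

\subsection{Tautological cycles}

Consider the products on $M^m\times S^{k+l}$ of an element of $R(S^{k+l})$ with
pullbacks of the $e_j$ along projections onto $M\times S$. We denote by
$R(M^m\times S^k)$ the span of their push forwards to $M^m\times S^k$, for all $l$, and
call its elements \emph{tautological}. They are stable under products, and under pullback
along projections. By Proposition~\ref{p:integrals} they are also stable under push
forward along projections, and hence under composition of correspondences.

Let $\mathbb E$ be the complex on $M\times M$ with fibre $R\mathrm{Hom}(F,F')$ at $(F,F')$.
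By Grothendieck--Riemann--Roch,
\begin{equation}\label{e:GRR}
\ch(\mathbb E)=\mathrm{pr}_{12*}\bigl(\mathrm{pr}_{13}^*e^\vee\cdot\mathrm{pr}_{23}^*e
\cdot\mathrm{pr}_3^*\td(S)\bigr),
\end{equation}
where $e^\vee=\sum(-1)^je_j$. Markman's formula states that
\begin{equation}\label{e:Markman}
[\Delta_M]=c_6(-\mathbb E).
\end{equation}
It is proved in \cite{Mar1}; see \cite{MZ} for its validity in the Chow ring and for
twisted universal sheaves. Thus the diagonal of $M$ is tautological. So are the divisors
of $M$, by the Mukai homomorphism. So also are its Chern classes, because
$\ch(T_M)=2-\Delta_M^*\ch(\mathbb E)$.

\begin{prop}\label{p:inj}
If the cycle class map is injective on $R(S^{5m+k})$, then it is injective on
$R(M^m\times S^k)$. In particular it is always injective on $R(M)$.
\end{prop}

\begin{proof}
The class $c_6(-\mathbb E)$ is a polynomial in the $\ch_j(\mathbb E)$ with $j\ge1$. Each
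of its monomials has at most five factors, except for $\ch_1(\mathbb E)^6$. Since
$H^1(M)=0$, this last is a sum of exterior products of polynomials in divisors. By
\eqref{e:GRR} and \eqref{e:Markman} we can therefore write
\[
[\Delta_M]=\sum_i\int_{S^{l_i}}\alpha_i(x,z)\,\beta_i(x',z),\qquad l_i\le5,
\]
with $\alpha_i$ and $\beta_i$ in $R(M\times S^{l_i})$. Here $(x,x')$ denotes the
coordinates on $M\times M$ and $z$ that on $S^{l_i}$, and the integral denotes push
forward.

Put $Z=M^{m-1}\times S^k$. For $a$ in $R(M\times Z)$ we obtain
\[
a=\sum_i\int_{S^{l_i}}\Bigl(\int_Ma\,\alpha_i\Bigr)\beta_i .
\]
The inner integral lies in $R(Z\times S^{l_i})$, and it is homologically trivial if $a$
is. The first statement follows by induction on $m$. The second follows from
Theorem~\ref{t:VY}, because $5\le2\dim T+1$.
\end{proof}

\begin{lem}\label{l:OT}
The group $O(T)$ acts on $H^*(M)$ by graded algebra automorphisms which preserve the
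integral and fix the class of $e$. Every $O(T)$-invariant class in $H^*(M^m\times S^k)$
is the class of a tautological cycle.
\end{lem}

\begin{proof}
By \eqref{e:Markman}, the K\"unneth components of the $e_j$ generate $H^*(M)$. Let $A$ be
the symmetric algebra on one copy of $H^*(S)$ for each $j$, and $A\to H^*(M)$ the
resulting surjection. By Poincar\'e duality, its kernel is the radical of the form
$(a,a')\mapsto\int_Maa'$. This form is $O(T)$-invariant by
Proposition~\ref{p:integrals}, so the action of $O(T)$ on $A$ descends.

Since $O(T)$ is reductive, an invariant class in $H^*(M^m\times S^k)$ lifts to an
invariant of $A^{\otimes m}\otimes H^*(S^k)$. It is thus a sum of contractions of products
of the $e_j$ with invariant classes on powers of $S$. The latter classes come from
tautological cycles.
\end{proof}

\section{Involutions}\label{s:inv}

\emph{In this section $S$ and $M$ are as in Section~\ref{s:moduli}, and we assume that
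either $\dim T\ge5$ or $h(S)$ is finite-dimensional.} By Theorem~\ref{t:VY}, the cycle
class map is then injective on $R(S^{10})$.

\subsection{The cohomology ring}\label{ss:coh}

Write $q$ for the Beauville--Bogomolov form on $H^2=H^2(M)$. Under the
Looijenga--Lunts--Verbitsky Lie algebra $\mathfrak{so}(H^2\oplus\Q^2)$, the cohomology of
a variety of type $\mathrm{K3}^{[3]}$ is the sum of two irreducible representations
\cite[\S3]{GKLR}:
\[
H^*(M)=V\oplus U,\qquad U\cong\textstyle\bigwedge^2(H^2\oplus\Q^2).
\]
Here $V$ is the subalgebra generated by $H^2$, and $V^{2i}=\Sym^iH^2$ for $i\le3$. The
summand $U$ is the orthogonal complement of $V$ for the Poincar\'e pairing. Its graded
pieces are
\[
U^4\cong H^2,\qquad U^6\cong\textstyle\bigwedge^2H^2\oplus\Q,\qquad U^8\cong H^2 .
\]
If $p:H^2\to U^4$ denotes the first isomorphism, then with a suitable normalisation of the
second we have
\begin{equation}\label{e:mult}
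\eta\cdot p(\xi)=(\eta\wedge\xi,\ q(\eta,\xi)).
\end{equation}

\begin{lem}\label{l:scalar}
Let $g$ be a graded algebra automorphism of $H^*(M)$ which preserves the integral. Then
$gp=c\,pg$ on $H^2$ for some scalar $c$. If $g$ lies in $O(T)$, then $c=1$.
\end{lem}

\begin{proof}
The automorphism $g$ preserves $V$, and hence $U$. For an isotropic $\xi$ in
$H^2\otimes\mathbf C$ we have $\xi\cdot p(\xi)=0$, so that $g\xi\cdot gp(\xi)=0$. By
\eqref{e:mult}, $p^{-1}gp(\xi)$ is proportional to $g\xi$. The isotropic cone is
irreducible and spans $H^2\otimes\mathbf C$, so the factor $c$ is constant.

On $O(T)$ the scalar $c$ is a character. It occurs in $U^4$, because $H^2$ contains
non-zero invariants. Now $U^4\cong H^4(M)/\Sym^2H^2$ is spanned by K\"unneth components of
the $e_j$, and so is a quotient of a sum of copies of $H^*(S)$. The only character of
$O(T)$ occurring in $H^*(S)$ is the trivial one.
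\end{proof}

\subsection{The grading}\label{ss:grading}

\begin{prop}\label{p:lift}
If $3m+k\le10$, every $O(T)$-invariant class in $H^*(M^m\times S^k)$ is the class of a
unique tautological cycle.
\end{prop}

\begin{proof}
Existence is Lemma~\ref{l:OT}. By \ref{ss:coh}, Lemma~\ref{l:scalar} and Poincar\'e
duality, each $H^{2i}(M)$ is a direct summand, as an $O(T)$-module, of a sum of
representations $T^{\otimes j}$ with $j\le3$. Lemma~\ref{l:OT} thus gives a sum $N$ of Tate
twists of the motives $t^{\otimes j}$ with $j\le3$, and tautological morphisms
$h(M)\to N\to h(M)$ whose composite is the identity in cohomology. The composite is itself
the identity, by Proposition~\ref{p:inj} with $m=2$.

A tautological cycle on $M^m\times S^k$ is therefore determined by its images under
$h(M)\to N$ on each factor $M$. These are tautological cycles on powers $S^l$ with
$l\le3m+k$, where the cycle class map is injective.
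\end{proof}

The K\"unneth projectors of $M$, the projectors onto $V$ and $U$, and the isomorphisms of
\ref{ss:coh} are all $O(T)$-invariant. By Proposition~\ref{p:lift} they lift to tautological
morphisms, and the identities between them and the product lift also. In particular we
obtain a grading
\begin{equation}\label{e:grading}
h(M)=\bigoplus_{i=0}^6h^{2i}(M)
\end{equation}
of the algebra $h(M)$. A tautological cycle of codimension $i$ on $M$ lies in
$h^{2i}(M)$, and a tautological endomorphism of $h(M)$ respects the grading.

We keep the letters $V$, $U$ and $p$ for the lifts. Writing $h^2$ for $h^2(M)$ and $\rho$
for $\rho(M)$, we have $h^2=t\oplus\bL^{\oplus\rho}$, and
\begin{equation}\label{e:U}
\begin{aligned}
U^4&=t(-1)\oplus(\bL^2)^{\oplus\rho},\\
U^6&=(\textstyle\bigwedge^2t)(-1)\oplus t(-2)^{\oplus\rho}\oplus(\bL^3)^{\oplus r},\\
U^8&=t(-3)\oplus(\bL^4)^{\oplus\rho},
\end{aligned}
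\end{equation}
where $r=\binom\rho2+1$. The morphism $p:h^2(-1)\to U^4$ is an isomorphism, and
\eqref{e:mult} holds for motives. The summand $U$ is stable under multiplication by $h^2$,
and it is the orthogonal complement of $V$ for the pairing defined by the trace
$h(M)\to\bL^6$.

Hard Lefschetz for an ample divisor also lifts. It shows that an algebra endomorphism of
$h(M)$ is the identity on $V$ if it is so on $h^2$, and is the identity if it is so on
both $h^2$ and $U^4$.

\subsection{The rigidity theorem}

\begin{thm}\label{t:rigid}
Let $s$ be an automorphism of the algebra $h(M)$ with $s^2=1$. Suppose that $s$ preserves
the trace and is the identity on $t$. Then $s$ is tautological.
\end{thm}

\begin{proof}
The action of $s$ on $H^2$ fixes $T$ and preserves $\NS(M)$, so it commutes with $O(T)$.
By Lemma~\ref{l:scalar} the same holds on $U^4$, and hence on $H^*(M)$. Let $s_0$ be the
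tautological lift of this action. By Proposition~\ref{p:lift}, $s_0$ is an involution of
the algebra $h(M)$ which preserves the trace. It is the identity on $t$, and by
Lemma~\ref{l:scalar} it acts on $p(t)$ by a scalar $c=\pm1$.

Put $u=s_0s$. This is an algebra automorphism which preserves the trace, acts trivially on
cohomology, and satisfies
\begin{equation}\label{e:inverse}
u^{-1}=s_0us_0 .
\end{equation}
It is the identity on $t$ and on divisors, hence on $h^2$ and on $V$. It therefore
preserves $U$. It remains to show that
\[
y=(u-1)p:\ t(-1)\oplus(\bL^2)^{\oplus\rho}\to U
\]
is zero.

The components of $y$ with respect to \eqref{e:U} are homologically trivial cycles on
powers of $S$. A component with target a summand of $t^{\otimes j}(-n)$ has codimension
$3-n$ if its source is $t(-1)$, and $2-n$ if its source is $\bL^2$. On a power of $S$, a
homologically trivial cycle of codimension at most $1$ is zero. So only two components can
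be non-zero, namely
\[
a:t(-1)\to t(-1)\subset U^4,\qquad b:t(-1)\to(\textstyle\bigwedge^2t)(-1)\subset U^6 .
\]
In particular $u$ fixes $p(D)$ for every divisor class $D$.

Take $D\ne0$. By \eqref{e:mult}, the product of $D$ with $p|_t$ is minus the product of
the inclusion of $t$ with $p(D)$. The latter is fixed by $u$. Hence $D\cdot(a+b)=0$. Since
$D\cdot a$ has target $U^6$ and $D\cdot b$ has target $U^8$, we get $D\cdot a=0$. By
\eqref{e:mult}, multiplication by $D$ on the summand $t(-1)$ of $U^4$ has a left inverse.
Thus $a=0$, and $up=p+b$ on $t(-1)$.

The summand $(\bigwedge^2t)(-1)$ of $U^6$ is a direct summand of the product of $t$ with
$p(t)$. It follows that $s_0$ acts on it by $c$. It follows also that $u$ acts on it as the
identity modulo $U^8$. By the first fact and \eqref{e:inverse}, $u^{-1}p=p+b$ on $t(-1)$.
Applying $u$ gives $b+ub=0$. By the second fact, the component of this equation in $U^6$
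is $2b=0$. Thus $y=0$, so that $u=1$ and $s=s_0$.
\end{proof}

\section{Sixfolds of generalised Kummer type}\label{s:Kummer}

\emph{In this section $X$ is a projective hyper-K\"ahler variety of type
$\mathrm{Kum}^3$.}

\subsection{The resolution}\label{ss:res}

We use the following results of Floccari (\cite{Flo}; see also \cite[\S1]{FF}). The group
$G\cong(\Z/2)^5$ acts symplectically on $X$, and it preserves each of the sixteen
fourfolds $W_\sigma$. The blow-up $Y$ of the singular locus of $X/G$ is a crepant
resolution, and is a projective variety of type $\mathrm{K3}^{[3]}$. It has sixteen
exceptional divisors $E_\sigma$, and $\rho(Y)=\rho(X)+16$.

Since $X/G$ has a crepant resolution, the stabiliser of each point of $X$ is generated by
symplectic reflections \cite{Ver}. The stabiliser is an elementary abelian $2$-group, so
the isotypic components of the tangent space are symplectic. The $(-1)$-eigenplanes of
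distinct reflections are thus distinct isotypic components. Hence locally the action is
that of $\{\pm1\}^r$ on $(\mathbf C^2)^r\times\mathbf C^{6-2r}$, and the $W_\sigma$ meet
transversally.

Let $b:\widetilde X\to X$ be obtained by blowing up the $W_\sigma$ successively, in any
order, and let $F_\sigma$ be the exceptional divisors. The local description gives
$Y=\widetilde X/G$. The quotient map $f:\widetilde X\to Y$ is ramified exactly along the
$F_\sigma$, with $f^*E_\sigma=2F_\sigma$. Thus $f^*$ identifies the algebras $h(Y)$ and
$h(\widetilde X)^G$, and $b^*$ identifies $h(X)^G$ with a subalgebra of $h(Y)$. The normal
bundle of $W_\sigma$ is symplectic, so at each stage the centre blown up has a normal
bundle with trivial determinant.

\begin{lem}\label{l:chern}
In $CH(\widetilde X)$ we have $b^*[W_\sigma]=-F_\sigma^2$ and
\[
f^*\ch(\Omega_Y)=b^*\ch(\Omega_X)
+\sum_\sigma\bigl(e^{2F_\sigma}-e^{F_\sigma}-e^{-F_\sigma}+e^{-2F_\sigma}\bigr).
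\]
\end{lem}

\begin{proof}
Consider the blow-up $b_0:\widetilde Z\to Z$ of a smooth subvariety $i:W\to Z$ of
codimension $2$ whose normal bundle has trivial determinant. Write $j:F\to\widetilde Z$
for the exceptional divisor and $\beta:F\to W$ for the projection. The key formula for a
blow-up reads
\begin{equation}\label{e:key}
b_0^*i_*(x)=-j_*(F|_F\cdot\beta^*x).
\end{equation}
Taking $x=1$ gives the first assertion.

The cokernel of $b_0^*\Omega_Z\to\Omega_{\widetilde Z}$ is
$j_*\Omega_{F/W}=j_*\sO_F(2F)$, which has Chern character $e^{2F}-e^F$. Therefore
\[
\ch(\Omega_{\widetilde X})=b^*\ch(\Omega_X)+\sum_\sigma(e^{2F_\sigma}-e^{F_\sigma}).
\]
On the other hand the cokernel of $f^*\Omega_Y\to\Omega_{\widetilde X}$ is
$\bigoplus_\sigma\sO_{F_\sigma}(-F_\sigma)$, with Chern character
$\sum_\sigma(e^{-F_\sigma}-e^{-2F_\sigma})$. Subtracting gives the formula.
\end{proof}

\begin{lem}\label{l:reflections}
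There are commuting involutions $s_\sigma$ of the algebra $h(Y)$, preserving the trace,
such that $\prod_\sigma(1+s_\sigma)/2$ is the projector $b^*b_*$ onto $h(X)^G$. If $S$ is a
K3 surface with transcendental motive $t$, then $s_\sigma\varphi=\varphi$ for every
morphism $\varphi:t\to h(Y)$.
\end{lem}

\begin{proof}
With the notation of the preceding proof,
\[
h(\widetilde Z)=b_0^*h(Z)\oplus j_*\beta^*h(W)(-1).
\]
This is a $\Z/2$-grading of the algebra $h(\widetilde Z)$. Indeed the projection formula
and \eqref{e:key} give
\[
b_0^*z\cdot j_*\beta^*x=j_*\beta^*(i^*z\cdot x),\qquad
j_*\beta^*x\cdot j_*\beta^*x'=-b_0^*i_*(xx'),
\]
and the same identities hold after taking the product with any smooth projective variety.
The trace vanishes on the second summand. So $2b_0^*b_{0*}-1$ is an involution of the
algebra which preserves the trace.

Apply this with $\widetilde Z=\widetilde X$, blowing up $W_\sigma$ last. The resulting
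involution commutes with $G$, and so defines $s_\sigma$. Since the centres are transversal,
base change shows that the projectors $(1+s_\sigma)/2$ commute and have product $b^*b_*$.

Finally, a morphism $t\to h(W)(-1)$ is given by a divisor class on $S\times W$. It is zero,
because $\Pic(S\times W)=\Pic(S)\oplus\Pic(W)$. Hence $\varphi$ factors through the summand
fixed by $s_\sigma$.
\end{proof}

\begin{lem}\label{l:model}
There exist $S$, $H$ and $M$ as in Section~\ref{s:moduli}, and an isomorphism of algebras
$h(Y)\cong h(M)$ which preserves the trace and the Chern classes. The transcendental Hodge
lattices of $S$ and $Y$ are isometric, and $\dim T=7-\rho(X)$.
\end{lem}

\begin{proof}
Markman attaches to $Y$ a primitive embedding of $H^2(Y,\Z)$ in an even unimodular lattice
$\Lambda$ of signature $(4,20)$. Its orthogonal complement is generated by a vector $w$ of
square $4$. Give $\Lambda$ the Hodge structure extending that of $H^2(Y,\Z)$ for which $w$
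has type $(1,1)$. Two varieties of type $\mathrm{K3}^{[3]}$ are birational if their pairs
$(\Lambda,\pm w)$ are Hodge isometric. For a moduli space of stable sheaves on a K3 surface,
the pair consists of the Mukai lattice and the Mukai vector \cite[\S9]{Mar2}.

The lattice $\NS(Y)$ is even and indefinite of rank at least $17$. As it is primitive in
$\Lambda$, its discriminant group has at most $7$ generators. It therefore contains a
unimodular hyperbolic plane \cite[Corollary 1.13.5]{Nik}. The orthogonal complement of this
plane in $\Lambda$ is a K3 lattice containing $w$. By surjectivity of the period map, it is
Hodge isometric to $H^2(S,\Z)$ for some K3 surface $S$.

The image $H$ of $w$ is primitive of type $(1,1)$ and square $4$, so $S$ is projective.
After a change of sign and reflections in $(-2)$-curves, we may take $H$ to be nef. Thus
$(\Lambda,w)$ is Hodge isometric to the Mukai lattice of $S$ with the vector $(0,H,0)$.
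Multiplication by $e^H$ sends this vector to $(0,H,4)$. Also $\rho(S)=\rho(Y)-1\ge16$, so
that $M$ is defined, and $Y$ is birational to $M$.

Rie{\ss} \cite{Rie} constructed a correspondence between any two birational projective
hyper-K\"ahler varieties, as a specialisation of the graph of an isomorphism. It respects
the diagonals, the small diagonals and the Chern classes (see also \cite{FV}), and so gives
the required isomorphism.
\end{proof}

\subsection{Proof of the Theorem}

We identify $h(Y)$ with $h(M)$ by Lemma~\ref{l:model}, and so regard $h(X)^G$ as a
subalgebra of $h(M)$.

\ref{i:BV}
The generators of $B(X)$ are $G$-invariant. Lemma~\ref{l:chern} expresses their images in
$CH(Y)$ as polynomials in divisors and Chern classes of $Y$. Thus $B(X)$ embeds in $R(M)$,
compatibly with cycle classes, and Proposition~\ref{p:inj} applies.

\ref{i:split}
Suppose first that $\rho(X)=1$. Then $\dim T=6$, and Section~\ref{s:inv} applies. By
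Lemma~\ref{l:reflections} and Theorem~\ref{t:rigid}, each $s_\sigma$ is tautological. The
projector onto $h(X)^G$ is then tautological, and so respects the grading
\eqref{e:grading}. This gives the grading of $h(X)^G$. The elements of $B(X)$ are
homogeneous because they are tautological.

In general, $X$ is a fibre of a polarised family over a smooth curve whose geometric generic
fibre has Picard number $1$. The group $G$ is invariant under deformation \cite{HT}. After a
finite base change it therefore acts on the family, and the $W_\sigma$ extend. The projectors
defining the grading on the geometric generic fibre specialise to $X$. So do the identities
expressing their orthogonality, their multiplicativity, and the homogeneity of the Chern
classes and the $[W_\sigma]$. Every divisor class on $X$ lies in $h^2$, because $CH^1(X)$
injects into $H^2(X)=H^2(X)^G$. Multiplicativity now gives the assertion for all of $B(X)$.

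\ref{i:powers}
The surfaces $S$ and $S_X$ have Hodge isometric transcendental lattices, and hence isomorphic
Chow motives \cite{Huy}. So $h(S)$ is finite-dimensional, and Section~\ref{s:inv} applies
whatever the Picard number. The $s_\sigma$ are again tautological. Up to a non-zero scalar,
the image of $\sum_g[\Gamma_g]$ in $CH(Y\times Y)$ is the cycle defining the projector
$\prod_\sigma(1+s_\sigma)/2$. Hence $B(X^m)$ embeds in $R(M^m)$. The cycle class map is
injective there by Theorem~\ref{t:VY} and Proposition~\ref{p:inj}. \qed

\subsection{Concluding remarks}

The grading in \ref{i:split} plays for $X/G$ the part which the eigenspaces of multiplication
by an integer play for an abelian variety. In \cite{OS}, morphisms of algebras with involution
are shown to lift uniquely by using the freeness of the motive of an abelian variety.
Theorem~\ref{t:rigid} is a substitute for this. The algebra $h(M)$ is not free, but it has only
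one generator beyond $h^2$, and the image of that generator is controlled by divisors.

Two questions are left open. The first is whether the grading extends from $h(X)^G$ to $h(X)$,
as it does for the generalised Kummer varieties themselves \cite{FTV}. The second is whether the
Theorem holds in other dimensions. The method depends on a crepant resolution of type
$\mathrm{K3}^{[n]}$ for a finite quotient of $X$, and for a general member of the Kummer series
of dimension greater than $2$ we know of one only in dimension $6$.

\end{document}
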